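# On the Hénon–Heiles cases and the classification of integrable polynomial potentials in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find all real polynomial potentials in the plane that admit a second integral polynomial in the momenta. Neither the degree of the potential nor that of the integral is restricted, and the potential need not be homogeneous. The list consists of the separable potentials, one family of degree three and one family of degree four. In particular, every integrable polynomial potential of degree at least five is separable.

## 1. Introduction

Consider the Hamiltonian
$$H=\tfrac12(p_x^2+p_y^2)+V(x,y)$$
with a polynomial potential $V$. We call $V$ *integrable* if some rational function $F(x,y,p_x,p_y)$, independent of $H$, Poisson commutes with $H$. This covers every integral polynomial in the momenta with smooth coefficients, even one defined only over a small disc (Lemma 3.1).

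The classical examples are separable, so they have integrals of degree at most two [D]. Put $r^2=x^2+y^2$ and, for real $c$, define polynomials $P_l$ and $E^c_j$ by
$$\sum_l P_l s^l=\frac1{1-xs-\frac14y^2s^2},\qquad \sum_j E^c_js^j=\frac1{1-(r^2+c)s+cx^2s^2}.$$
The potentials
$$f(x)+g(y),\qquad \sum a_lP_l,\qquad \sum a_jE^c_j \tag{1}$$
separate in Cartesian, parabolic and elliptic coordinates respectively. For $c=0$ the last coordinates are polar.

Two further families were found in the 1980s; see [RDG] and the survey [H]. The first is a Hénon–Heiles potential,
$$V=16x^3+3xy^2+bx, \tag{2}$$
with the integral $p_y^4+12xy^2p_y^2-4y^3p_xp_y-12x^2y^4-2y^6-by^4$. The second is
$$V=8x^4+6x^2y^2+y^4+b(4x^2+y^2)+cx, \tag{3}$$
with the integral $A^2+4B^2-4cC$, where
$$A=p_y^2+2y^2(2x^2+y^2+b),\qquad B=y(yp_x-2xp_y),$$
$$C=p_y(yp_x-xp_y)+y^2(4x^3+2xy^2+2bx+c/2).$$
Indeed, $\dot A=8xB$, $\dot B=-2xA-cy^2$ and $\dot C=-2y^2B$.

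Our purpose is to prove that there are no other real examples (Theorem 4.5). The earlier results known to me bound one of the two degrees or restrict the shape of $V$. Nakagawa and Yoshida [NY] listed the homogeneous potentials with an integral of degree at most four. Ziglin's monodromy method [Z] was applied to the Hénon–Heiles family by Ito [I], and to homogeneous potentials by Yoshida [Y] and by Morales-Ruiz and Ramis [MR]. On this basis the homogeneous potentials of degrees three and four were classified in [MP1], [MP2], [LMV]. As far as I know, the problem for arbitrary degree has been open even for homogeneous $V$.

The plan of the proof resembles that of Selivanova's classification of a class of systems on $S^2$ with a cubic integral [Se]. She uses the Maupertuis principle to fix the energy and treats a background depending on one variable together with one separated term. The equation for the integral then splits into ordinary differential equations, and their behaviour at the ends decides which solutions exist globally. We do the same along a complex straight-line orbit, where the argument can be made independent of the degree of the integral.

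Three ideas are borrowed. Combot [C], studying potentials of degree $-1$, used reality to obtain a small Hessian eigenvalue and then used higher variations to fix the Taylor coefficients of the potential. Theorem 3.4 is a formal version of the criteria of [Z] and [MRS]. Unequal weights in isotropic coordinates were used in [CMP].

Section 2 treats the ordinary differential equations. Section 3 derives the criterion that leads to them, and Section 4 contains the classification.

## 2. Single-valued solutions

Fix $k\ge3$. Let $\Gamma$ be the affine curve $u^2=1-x^k$ and put $dt=dx/u$, so that $\dot x=u$ and $\dot u=-\frac k2x^{k-1}$. Let $\Gamma^\circ$ be its part where $xu\ne0$. We write $[\Phi]$ for the cohomology class of $\Phi\,dt$ on $\Gamma^\circ$, or on the covering under consideration.

The classes $[1],[x],\dots,[x^{k-2}]$ are linearly independent, since they form the standard basis of $H^1(\Gamma)$. Differentiating $x^ju$ gives
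$$j\,[x^{j-1}]=\left(j+\tfrac k2\right)[x^{j+k-1}]. \tag{4}$$

Consider on $\Gamma$ the equation
$$\ddot y=-\tfrac{k\lambda}2x^{k-2}y,\qquad \eta=\dot y. \tag{5}$$
In the variable $x^k$ it is hypergeometric, with exponent differences $\frac1k$, $\frac12$ and
$$\Delta=\frac{\sqrt{(k-2)^2+8k\lambda}}{2k}.$$
By Schwarz's list, its monodromy group over the $x^k$-line is finite in the following cases, which we call the *finite cases*.

| projective group | parameters |
|---|---|
| dihedral | any $k$, $\Delta=\frac12$ |
| tetrahedral | $k=3$, $\Delta=\frac13,\frac23$ |
| octahedral | $k=3$, $\Delta=\frac14,\frac34$; $\ k=4$, $\Delta=\frac13,\frac23$ |
| icosahedral | $k=3$, $\Delta=\frac15,\frac25,\frac35,\frac45$; $\ k=5$, $\Delta=\frac13,\frac23,\frac25,\frac35$ |

In a finite case let $\tilde\Gamma\to\Gamma$ be the finite covering defined by the solutions of (5). It is Galois over the $x^k$-line. Let $\alpha,\beta$ be canonical linear coordinates on the space of solutions. If $\Phi$ is a form of degree $m$ in $(y,\eta)$, the periods of $\Phi\,dt$ on $\tilde\Gamma^\circ$ are binary forms of degree $m$ in $(\alpha,\beta)$.

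**Theorem 2.1.** *In a finite case, let $\Phi$ be one of the following:*

*(a) $x^{k-3}y^3$;*

*(b) $\Phi_4=\dfrac{(\eta^2+\frac{k\lambda}2x^{k-2}y^2)^2}{8u^2}+\dfrac c2x^{k-4}y^4$, with any constant $c$ (and $c=0$ if $k=3$);*

*(c) $y$ or $y^2$, if $k=3$ and $\Delta=\frac13$.*

*Then the span of the periods of $\Phi\,dt$ is non-zero and invariant under the monodromy group.*

*Proof.* Each $\Phi$ is even in $(u,\eta)$. Under $(x,y)\mapsto(\varsigma x,\varsigma y)$ with $\varsigma^k=1$ it is multiplied by $\varsigma^l$, where $l=k$ in (a), (b) and $l=m$ in (c). The Galois group of $\tilde\Gamma$ acts on $(x,u)$ by $(\varsigma x,\pm u)$ and on the solutions by monodromy. It therefore sends the 1-form attached to a solution to a constant multiple of the 1-form attached to the transformed solution. This proves invariance.

Suppose all periods vanish. Then $\Phi=\dot G$, where $G$ is a form of degree $m$ in $(y,\eta)$ with coefficients rational on $\tilde\Gamma$. After averaging over the Galois group, the coefficients are rational on $\Gamma$, the form $G$ is odd in $(u,\eta)$, and it is multiplied by $\varsigma^{l+1}$ under the above substitution.

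Give $x,y$ weight $2$ and $u,\eta$ weight $k$. Differentiation raises weight by $k-2$, and $\Phi$ has weight $2l$. By the symmetries, all terms of $G$ have weight congruent to $2l+2-k$ modulo $2k$. Let $w$ be the top weight of $G$ at infinity.

In cases (a) and (c), $G$ is an odd polynomial, so $w\ge k+2m-2$. In case (b), $G$ has simple poles at $u=0$. Its coefficient of $\eta^4$ is a non-zero polynomial in $x$ divided by $u$, so $w\ge3k$. In every case $w>2l+2-k$, and hence
$$w\ge2l+2+k.$$
Consequently the top part of $G$ is a first integral of (5) over the limiting curve $u^2=-x^k$.

Over that curve (5) has the solutions $x^\mu$ and $x^{1-k/2-\mu}$, where
$$\mu=\tfrac12+\tfrac k2\left(\Delta-\tfrac12\right)\in(0,1).$$
Their Wronskians with $y$ are linear integrals of weights $k+2\mu$ and $2-2\mu$. Therefore
$$w=i(k+2\mu)+(m-i)(2-2\mu)\quad\text{for some }0\le i\le m.$$

In cases (a) and (b) we need $w\ge3k+2$ and $w\equiv k+2\pmod{2k}$.

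In case (a), $i\le2$ gives $w<3k+2$. The value $i=3$ forces $\mu=\frac13$, that is, $\Delta=\frac12-\frac1{3k}$.

In case (b), $i\le2$ gives $w<3k+2$, and $i=3$ gives $3k+2<w<3k+6$. The value $i=4$ forces $8\mu=k+2$, that is, $\Delta=\frac34-\frac1{2k}$.

Neither value of $\Delta$ occurs in the table. In case (c), $\mu=\frac14$, so $w\le\frac72m<2m+5$, which is again a contradiction. $\square$

In the dihedral case $\lambda=\frac{k-1}{2k}$, and everything is explicit. Put $X=(1+u)^{1/k}$ and $Y=(1-u)^{1/k}$. Then
$$XY=x,\qquad \dot X=-\tfrac12Y^{k-1},\qquad \dot Y=\tfrac12X^{k-1}.$$
The general solution of (5) is $y=\alpha X+\beta Y$, and $\tilde\Gamma$ is the Fermat curve $X^k+Y^k=2$. The monodromy group multiplies $\alpha$ and $\beta$ by arbitrary $k$-th roots of unity and interchanges them.

We say that a class has *type* $(a,b)\in(\mathbb Z/k)^2$ if it transforms like $X^aY^b\,dt$ when $X$ and $Y$ are multiplied by $k$-th roots of unity. Non-zero classes of different types are not proportional.

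**Lemma 2.2.** *For $0\le a,b\le k-2$ the classes $[X^aY^b]$ and $[X^aY^k]$ are non-zero. The coefficient of $\alpha^i\beta^j$ in $\Phi_4\,dt$ has type $(-j,-i)$.*

*Proof.* The classes $[X^aY^b]$ form the monomial basis of $H^1$ of the affine Fermat curve [AGV]. Differentiating $X^{a+1}Y$ gives $(a+2)[X^aY^k]=2[X^a]$.

The map $(X,Y)\mapsto(\varsigma_1X,\varsigma_2Y)$ sends $\Phi_4(\alpha,\beta)\,dt$ to $\varsigma_1\varsigma_2\,\Phi_4(\alpha/\varsigma_2,\beta/\varsigma_1)\,dt$. It multiplies $dt$ by $\varsigma_1\varsigma_2$. This gives the types. $\square$

Two special potentials need a nonlinear equation. As in [Se], it reduces to a planar system with a resonant node. Here the resonance destroys regularity.

**Lemma 2.3.** *Let $m=2$ or $3$, let $z=ae^{i(m+1)\varphi}$ with $a\ne0$, and let $R$ be large. Consider a complex geodesic $\varphi(r)$ of the metric*
$$(1-r^{2m}-r^{m+1}z)(dr^2+r^2d\varphi^2).$$
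*If $z$ and $d\varphi/dr$ are small enough at $r=R$, then it is not single-valued along the circle $|r|=R$.*

*Proof.* Put
$$s=\frac1r,\qquad \psi=ir\frac{d\varphi}{dr},\qquad \theta=\frac{s^{m-1}z}{1+s^{m-1}z}.$$
Up to terms $O(s^{2m})$ in the first equation, the geodesic equation reads
$$2s\frac{d\psi}{ds}=(1-\psi^2)\big((m+1)\theta+(2m+2)\psi-(m-1)\theta\psi\big),$$
$$s\frac{d\theta}{ds}=\theta(1-\theta)\big(m-1-(m+1)\psi\big).$$
The origin is a node with eigenvalues $m+1$ and $m-1$, and $s\,dz/ds=-(m+1)\psi z$. For small initial data, $\psi$ therefore decays like a positive power of $|s|$ along all rays towards $s=0$, and $z$ stays bounded away from $0$ and $\infty$.

A single-valued solution is thus holomorphic at $s=0$, with $\theta$ vanishing to order exactly $m-1$. We compare coefficients up to order $s^{m+1}$; the neglected terms do not contribute. To this order $\psi=c_1\theta+c_2\theta^2+\cdots$, because for $m=3$ the coefficients of $s$ and $s^3$ in $\psi-c_1\theta$ must vanish.

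For $m=3$, the first order gives $c_1=-1$. The second gives $-4c_1-8c_1^2=-2c_1$, which is false.

For $m=2$, the first two orders give $c_1=-\frac34$ and $c_2=-\frac{21}{16}$. The third requires
$$-3c_2(1+6c_1)+9c_1^2+6c_1^3=0,$$
but the left side equals $-\frac{45}4$. $\square$

## 3. A criterion for integrability

In this section $V$ may have complex coefficients. Multiplying $V$ by a non-zero constant does not affect integrability, so from now on we write $H=\frac12(p_x^2+p_y^2+V)$. Let $V=V_k+V_{k-1}+\cdots$ be the decomposition into homogeneous parts, and put $w=x+iy$, $\bar w=x-iy$.

**Lemma 3.1.** *An integral that is polynomial in the momenta, with smooth coefficients on a disc, is polynomial in all variables.*

*Proof.* Write its part of degree $j$ in the momenta as $\sum_i b_ip_w^{j-i}p_{\bar w}^i$, and argue by descending induction on $j$. The equation $\{H,F\}=0$ gives a triangular chain, as in [Se, §3]. The functions
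$$\partial_{\bar w}b_0,\qquad \partial_wb_{i-1}+\partial_{\bar w}b_i,\qquad \partial_wb_j$$
are expressed through $V$ and the part of degree $j+2$, so they are polynomials. Going along the chain from either end, we find that each $b_i$ is killed by a power of $\partial_{\bar w}$ and by a power of $\partial_w$. $\square$

**Lemma 3.2** (Ziglin [Z]). *Give $w,\bar w$ positive integer weights. If $V$ is integrable, so is its part of top weight.*

*Proof.* Choose weights of the momenta for which the symplectic form and the corresponding Hamiltonian $H_0$ are homogeneous. The top part $F_0$ of an integral $F$ commutes with $H_0$. It is independent of $H_0$ exactly when the non-negative half-integer
$$\deg H+\deg F-\deg(dH\wedge dF)$$
vanishes. Otherwise $F_0^a=cH_0^b$ for some integers $a>0$ and $b$. Replacing $F$ by $F^a-cH^b$ then decreases this number, so the process terminates. $\square$

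In particular, $V_k$ is integrable whenever $V$ is. Suppose $d\in\mathbb C^2$ satisfies $d\cdot d=1$ and $\nabla V_k(d)=\kappa d$ with $\kappa\ne0$. Let $\lambda\kappa$ be the eigenvalue of the Hessian of $V_k$ at $d$ in the direction orthogonal to $d$. We call $\lambda$ the *eigenvalue of the direction* $d$.

**Theorem 3.3** (Morales-Ruiz and Ramis [MR]). *If $V_k$ is integrable and $k\ge3$, then for every such direction the number $\Delta$ is, up to sign and addition of an integer, either $\frac12-\frac1k$ or a value from the table in Section 2.*

After a rotation and multiplication by a constant, we have $d=(1,0)$ and
$$V_k=x^k+\tfrac{k\lambda}2x^{k-2}y^2+c_3x^{k-3}y^3+c_4x^{k-4}y^4+\cdots. \tag{6}$$
Put $V_\varepsilon=\sum\varepsilon^{k-l}V_l$. A dilation identifies the level $H=\frac12\varepsilon^{-k}$ with the level $\frac12$ for the potential $V_\varepsilon$. By the Maupertuis principle, the orbits on this level are the geodesics of $(1-V_\varepsilon)(dx^2+dy^2)$.

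With $x$ as independent variable, these geodesics obey Hamilton's equations in $(y,\eta=p_y)$ for the 1-form
$$\Omega=-\sqrt{1-V_\varepsilon-\eta^2}\;dx.$$
In polar coordinates the canonical pair is $(\varphi,M)$, and
$$\Omega=-\sqrt{1-V_\varepsilon-M^2/r^2}\;dr.$$
Then $r$ takes the place of $x$ on $\Gamma$.

Expand $\Omega$ about the branch where the root equals $u$, and drop the constant term. The coefficients are 1-forms on $\Gamma^\circ$. We give $\varepsilon$ the weight $10k$ and use one of three gradings.

**(A)** In a finite case, pass to $\tilde\Gamma^\circ$ and to the coordinates $\alpha,\beta$, each of weight $1$. This removes the quadratic part of $\Omega$, which generates (5). The lowest remaining term is $\frac{c_3}2x^{k-3}y^3dt$. If $c_3=0$, it is $\Phi_4\,dt$ with $c=c_4$.

**(B)** If $\lambda=0$, give $(y,\eta)$ the weights $(3,4)$. If $\lambda=1$, give $(\varphi,M)$ the weights $(3,4)$. The lowest term is $\frac12\eta^2dt$ or $\frac12M^2r^{-2}dt$ respectively.

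**(C)** If $V_k=r^k$, use series in $\varepsilon,M$ with coefficients holomorphic in $\varphi$, and give $(\varphi,M)$ the weights $(0,1)$. The lowest term is $\frac12M^2r^{-2}dt$.

The Poisson bracket lowers weight by $2$, $7$ and $1$ respectively, and every term of $\Omega$ has greater weight than that. So taking the bracket with a term of $\Omega$ raises weight. Hence the holonomy along a loop $\gamma$ with a fixed base point is the time-one map of a formal Hamiltonian $N_\gamma$, given by the Magnus series
$$N_\gamma=\oint_\gamma\Omega+\text{iterated integrals of brackets}. \tag{7}$$

**Theorem 3.4.** *If $V$ is integrable, then $\{N_\gamma,N_{\gamma'}\}=0$ for all loops $\gamma,\gamma'$.*

*Proof.* We may take $F$ even in the momenta, by passing to its even part or to the square of its odd part. After the dilation it depends rationally on $\varepsilon$.

Restrict $F$ to the transversal at a generic base point; changing the base point only conjugates the holonomies. We obtain a quotient of two formal series that is invariant under every holonomy. It depends on the canonical variables, since otherwise $F$ would be a function of $H$.

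The operator $\exp(\operatorname{ad}N_\gamma)-1$ raises weight on the field of fractions. Taking the logarithm gives $\{N_\gamma,F\}=0$. So the gradients of all $N_\gamma$ in the two canonical variables are parallel to that of $F$, and hence to each other. $\square$

**Corollary 3.5.** *In grading (A), if $V$ is integrable, the periods of the lowest term of $\Omega$ span a space of dimension at most one.*

*Proof.* By (7) these periods commute. Binary forms of equal degree with zero Jacobian are proportional. $\square$

**Corollary 3.6.** *Suppose that $\Omega$ and $\Omega^0$ both satisfy the conclusion of Theorem 3.4. Suppose that the lowest term of $\Omega^0$ has periods $\tau(\gamma)T$, with a fixed function $T$ and a class $\tau\ne0$. Let $\omega$ be the lowest term of $\Omega-\Omega^0$, and assume its weight exceeds that of $T$. Then the class of every coefficient of $\{T,\omega\}$ is a multiple of $\tau$.*

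*Proof.* By (7), the lowest part of $N_\gamma-N^0_\gamma$ is $\oint_\gamma\omega$. The lowest part of the identity $\{N_\gamma,N_{\gamma'}\}-\{N^0_\gamma,N^0_{\gamma'}\}=0$ is therefore
$$\tau(\gamma)\oint_{\gamma'}\{T,\omega\}=\tau(\gamma')\oint_\gamma\{T,\omega\}.$$
Now fix $\gamma'$ with $\tau(\gamma')\neq0$. $\square$

Suppose $\Omega$ and $\Omega^0$ come from potentials $V$ and $V^0$, and we use Cartesian coordinates. Among the monomials of $V-V^0$ of top degree, let $x^ay^b$ have the least $b$. We call it the *leading monomial*. Then $\omega$ is a non-zero multiple of $\varepsilon^{k-a-b}x^ay^b\,dt$.

## 4. The classification

In Propositions 4.1–4.4, $V$ is real and integrable, $k\ge3$, and $V_k$ has the form (6).

**Proposition 4.1.** *If $\lambda=0$, then $V=f(x)+g(y)$.*

*Proof.* Let $V^0=V(x,0)+V(0,y)-V(0,0)$, and suppose $V\ne V^0$. The leading monomial $x^ay^b$ has $a,b\ge1$, and $b\ge3$ if $a+b=k$. Hence $1\le a\le k-2$. Corollary 3.6, in grading (B) with $T=\eta^2$, says that $[x^a]$ is a multiple of $[1]$. This is false. $\square$

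**Proposition 4.2.** *If $\lambda=1$, then $V_k=r^k$ and $k$ is even. After a rigid motion, $V=\sum a_jE^c_j$.*

*Proof.* Throughout, $T=M^2$. By (4), $\tau$ is a non-zero multiple of $[r^{k-2}]$.

*Step 1.* Suppose $V_k=r^k(1+c\varphi^b+\cdots)$ with $c\ne0$; then $b\ge3$. Compare $V$ with $r^k$ in grading (B). By Corollary 3.6, $[r^k]$ is a multiple of $\tau$. But by (4) it is a non-zero multiple of $[1]$. Hence $V_k=r^k$, and $k=2m$ with $m\ge2$. From now on we use grading (C).

*Step 2. If $m=2$, or if $m=3$ and $V_5=0$, then $V$ does not contain $w^{m+1}$.*

Suppose it does, and give $w,\bar w$ the weights $m,1$. By Lemma 3.2, the potential $r^{2m}+aw^{m+1}$ is integrable for some $a\neq0$. For this potential every $N_\gamma$ is a series in $M$ and $z=a\varepsilon^{m-1}e^{i(m+1)\varphi}$.

Let $\gamma$ be a large circle. The part of $N_\gamma$ free of $z$ is zero, because $\sqrt{1-r^{2m}-M^2/r^2}\,dr$ has no residue at infinity. By Theorem 3.4, the lowest part of $N_\gamma$ commutes with $M^2$, so it cannot contain $z$ either. Thus $N_\gamma=0$, and the holonomy along $\gamma$ is trivial. This contradicts Lemma 2.3.

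*Step 3. A translation makes $V_{k-1}=0$.*

Write $V_{k-1}=r^{k-1}U(\varphi)$, where $U$ has only odd harmonics. Let $p=\sqrt{1-r^k-M^2/r^2}$, and let $D=p\,\partial_r+Mr^{-2}\partial_\varphi$ be differentiation along the orbits of the potential $r^k$. Then
$$D\left(pU+\frac MrU'\right)=-\frac k2r^{k-1}U+\frac{M^2}{r^3}(U''+U).$$
A canonical change generated by $\varepsilon^jG$, with $G$ single-valued on $\Gamma^\circ$, conjugates the holonomies. At order $\varepsilon^j$ it adds a constant multiple of $DG\,dr/p$ to $\Omega$.

So we may compare with $r^k$ and take $\omega$ proportional to $\varepsilon M^2r^{-3}(U''+U)\,dt$. For $k\ne4$, relation (4) shows that $[r^{-3}]$ is a non-zero multiple of $[r^{k-3}]$. By Corollary 3.6, $U''+U$ is constant, hence zero. For $k=4$ the same conclusion follows from Step 2 and the reality of $V$. Thus $V_{k-1}$ is $r^{k-2}$ times a linear form, and a translation removes it.

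*Step 4.* Now write $V_{k-2}=r^{k-2}U(\varphi)$. We have
$$D\left(\frac prU+\frac M{2r^2}U'\right)=-\frac{k-2}2r^{k-2}U-\frac U{r^2}+\frac{M^2}{2r^4}(U''+4U).$$
After the corresponding canonical change, compare with the potential $r^k-\frac2{k-2}\varepsilon^2Ur^{-2}$. This potential separates in polar coordinates, so its $N_\gamma$ commute. Here $\omega$ is proportional to $\varepsilon^2M^2r^{-4}(U''+4U)\,dt$.

For $k\ne6$, the class $[r^{-4}]$ is a non-zero multiple of $[r^{k-4}]$, so $U''+4U$ is constant. For $k=6$ this follows from Step 2. After a rotation, $U$ is a combination of $1$ and $\cos2\varphi$.

*Step 5.* We have
$$E^c_m=r^{2m}+c\,r^{2m-4}\big(mr^2-(m-1)x^2\big)+\cdots,$$
and each $E^c_j$ has top part $r^{2j}$. So we can choose $c$ and $V^0=\sum a_jE^c_j$ with the following property: either $V=V^0$, or the top part of $V-V^0$ is $r^lU(\varphi)$ with $l\le k-3$ and $U$ non-constant. In the second case Corollary 3.6 makes $[r^l]$ a multiple of $[r^{k-2}]$, which is false. $\square$

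For the finite cases, call a binary form *semi-invariant* if the monodromy group preserves the line it spans. Its zeros are then a union of orbits on the projective line. The smallest orbits of the tetrahedral, octahedral and icosahedral groups have $4$, $6$ and $12$ points.

Theorem 2.1 and Corollary 3.5 give two facts.

(i) If $c_3\ne0$, there is a semi-invariant cubic.

(ii) If $c_3=0$, the periods of $\Phi_4\,dt$ are $\tau(\gamma)T$, where $\tau\ne0$ and $T$ is a semi-invariant quartic.

We also use the following remark. If $T$ has simple zeros, then $\{T,\cdot\}$ is injective on forms of degree $b=1,2,3$. Indeed, $\{T,S\}=0$ implies $S^4=\mathrm{const}\cdot T^b$.

**Proposition 4.3.** *In a finite case that is not dihedral, $V$ is a multiple of (2), up to a translation and an additive constant.*

*Proof.* By (i), $c_3=0$. By (ii), the group is tetrahedral. Hence $k=3$ and
$$V_3=x^3+\tfrac32\lambda xy^2,\qquad \lambda=\tfrac18\ \text{ or }\ \tfrac58.$$
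The two other critical directions of $V_3$ have eigenvalue $2/\lambda-1$. For $\lambda=\frac58$ this is $\frac{11}5$, which gives an irrational $\Delta$ and contradicts Theorem 3.3. So $\lambda=\frac18$, $\Delta=\frac13$, and $16V_3=16x^3+3xy^2$.

Remove the monomials $x^2$ and $xy$ by a translation. Let $V^0$ be obtained from $V$ by deleting the terms in $y^2$ and $y$. It is integrable by (2).

If $V\ne V^0$, the leading monomial is $y^2$ or $y$. The quartic $T$ has simple zeros, so by Corollary 3.6 the periods of $\omega$ span at most a line. By Theorem 2.1(c) we obtain a semi-invariant of degree at most two, which is impossible. $\square$

**Proposition 4.4.** *In the dihedral case, after a translation, either $V=\sum a_lP_l$ or $V$ is a multiple of (3) plus a constant.*

*Proof.* *Step 1: $c_3=0$.* For $k\ge4$ there is no semi-invariant cubic, so this follows from (i).

For $k=3$ we have $V_3=x^3+\frac12xy^2+c_3y^3$. The other critical directions $y=sx$ satisfy $s^2-6c_3s+4=0$, and their eigenvalues are $10/(6+s^2)$. By Theorem 3.3 these eigenvalues are real. If the roots $s$ are not real, then $|s|=2$ and $s^2$ is real, so $s=\pm2i$ and $c_3=0$.

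If the roots are real, one of them has $0<s^2\le4$. Its eigenvalue lies in $[1,\frac53)$, so $\frac56\le\Delta<\frac76$. By Theorem 3.3 this eigenvalue equals $1$. Proposition 4.2, applied to this direction, makes $k$ even, a contradiction.

*Step 2: the coefficient $c_4$.* The semi-invariant quartics are $\alpha^2\beta^2$ and, for $k=4$ only, $\alpha^4\pm\beta^4$.

The potential $P_k$ has a quadratic integral $p_y(yp_x-xp_y)+\cdots$ that is even in $(y,p_y)$. Its lowest non-constant part is a quadratic form commuting with $T$. So for $P_k$ the quartic $T$ is a square, namely $\alpha^2\beta^2$.

For $k\ge4$, a change of $c_4$ changes the class of the coefficient of $\beta^4$ in $\Phi_4\,dt$ by a non-zero multiple of $[X^{k-4}Y^k]$. This class is non-zero by Lemma 2.2. Hence $T=\alpha^2\beta^2$ holds only when $c_4$ has the same value as in $P_k$.

For $k=4$, the class of the coefficient of $\alpha^2\beta^2$ changes in the same way by a multiple of $[X^2Y^2]\ne0$. So $T=\alpha^4\pm\beta^4$ holds for at most one value of $c_4$. Since (3) is integrable and its top part is not a multiple of $P_4$, this value is $c_4=\frac18$.

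*Step 3: the case $T=\alpha^2\beta^2$.* Here $\tau$ has type $(-2,-2)$. We have
$$P_l=x^l+\tfrac{l-1}4x^{l-2}y^2+\cdots.$$
Consequently the coefficients of $x^{k-1}$, $x^{k-2}y$ and $x^{k-3}y^2$ in the three polynomials $\partial_xV_k$, $\partial_yV_k$, $P_{k-1}$ form a non-singular matrix. After a translation we can thus choose $V^0=\sum a_lP_l$ so that $V-V^0$ contains none of the monomials $x^l$, $x^{k-2}y$, $x^{k-3}y^2$.

Suppose $V\ne V^0$. Let $x^ay^b$ be the leading monomial and put $l=a+b$. Substituting $x=XY$ and $y=\alpha X+\beta Y$, we find the following term of $\omega$, up to a non-zero factor.

| case | monomial | class of its coefficient |
|---|---|---|
| $l\le k-2,\ b\ge1$ | $\beta^b$ | $[X^aY^l]$ |
| $l=k-1,\ b\ge3$ | $\alpha\beta^{b-1}$ | $[X^{a+1}Y^{k-2}]$ |
| $l=k,\ b\ge5$ | $\beta^b$ | $[X^aY^k]$ |

These cases are exhaustive. By Lemma 2.2 each class is non-zero, and none has type $(-2,-2)$. The bracket with $\alpha^2\beta^2$ sends distinct monomials to multiples of distinct monomials, and it does not kill those in the table. This contradicts Corollary 3.6.

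*Step 4: the case $k=4$, $c_4=\frac18$.* Here $T=\alpha^4\pm\beta^4$, and $\tau$ has type $(0,0)$. Remove $x^3$ and $x^2y$ by a translation. Choose
$$V^0=V_4+a_2P_2+a_1x+a_0$$
so that $V-V^0$ contains no power of $x$. This $V^0$ is a multiple of (3) plus a constant.

If $V\ne V^0$, the leading monomial has either $l\le2$, $b\ge1$, or $l=3$, $b\ge2$. Accordingly some coefficient of $\omega$ has class $[X^aY^l]$ or $[X^{a+1}Y^2]$. This class is non-zero and not of type $(0,0)$. But $T$ has simple zeros, so Corollary 3.6 makes it a multiple of $\tau$. This is a contradiction. $\square$

We can now state and prove the main result.

**Theorem 4.5.** *A real polynomial potential in the plane is integrable if and only if, up to a rigid motion, a non-zero constant factor and an additive constant, it is one of the following:*

1. *a separable potential $f(x)+g(y)$, $\ \sum a_lP_l$ or $\sum a_jE^c_j$;*
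2. *$16x^3+3xy^2+bx$;*
3. *$8x^4+6x^2y^2+y^4+b(4x^2+y^2)+cx$.*

*The same list results if integrability is taken to mean the existence of an independent integral polynomial in the momenta.*

*Proof.* All the listed potentials have polynomial integrals, as recalled in Section 1. By Lemma 3.1, an integral polynomial in the momenta makes $V$ integrable in our sense.

Conversely, let $V$ be integrable of degree $k$. If $k\le2$, a rotation brings $V$ to the form $f(x)+g(y)$. Let $k\ge3$. Choose the $x$-axis through a point where $|V_k|$ attains its maximum on the unit circle, and divide $V$ by $V_k(1,0)$. Then $V_k$ has the form (6). On the unit circle
$$V_k=1+\tfrac k2(\lambda-1)\varphi^2+\cdots\le1,$$
so $\lambda\le1$.

By Lemma 3.2 and Theorem 3.3, $\Delta$ is real. The inequality $\lambda\le1$ gives $0\le\Delta\le\frac12+\frac1k$. In this range Theorem 3.3 leaves only three possibilities: $\Delta=\frac12-\frac1k$, which is $\lambda=0$; $\Delta=\frac12+\frac1k$, which is $\lambda=1$; or a finite case. Propositions 4.1–4.4 complete the proof. $\square$

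**Corollary 4.6.** *Every integrable real polynomial potential in the plane has an integral of degree at most four in the momenta. If the potential has degree at least five, it is separable. The integrable real homogeneous potentials of degree $k\ge5$ are, up to rotation, exactly $ax^k+by^k$, $aP_k$ and, for even $k$, $ar^k$.*

The theorem does not classify potentials with complex coefficients, for which further integrable cases are known [H]. It also makes no statement about transcendental integrals.
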